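\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\Sn{\mathbb S^{n-1}}
\newcommand\cA{\mathcal A}
\newcommand\CIc{\mathcal C^\infty_c}
\newcommand\Id{\operatorname{Id}}
\newcommand\SO{\operatorname{SO}}
\newcommand\supp{\operatorname{supp}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title[Rigidity for generalized backscattering]
{Rigidity and generic global uniqueness for generalized backscattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider backscattering with outgoing direction $S\theta$, where $S$ is
orthogonal and $\Id-S$ is invertible, for compactly supported potentials
in any dimension $n\ge2$. A potential with vanishing data is shown to be
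zero, and outside a set of infinite codimension the data determine the
potential globally. For $S=-\Id$, every potential which is analytic in the
angular variables is determined among all compactly supported Sobolev
potentials. In contrast, the projected transform of Melrose and Uhlmann is
not injective on complex potentials.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A potential on $\bbR^n$ depends on $n$ variables and its scattering
amplitude on $2n-1$. The count is balanced by tying the outgoing direction
to the incoming one, $\omega=S\theta$, with $S$ orthogonal and $\Id-S$
invertible. Ordinary backscattering is $S=-\Id$. In odd dimensions Melrose
and Uhlmann \cite{MU} cut these data off in time and projected them onto
the range of their linearization at zero. They proved that the resulting
map on $\dot H^{(n+1)/2}(B(\rho))$ is entire and Fredholm, and so is a local
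isomorphism outside a set of codimension two. Our purpose is to obtain
global conclusions.

We keep the cutoff in time but omit the projection, and work with compactly
supported potentials in $H^m(\bbR^n)$, for any $n\ge2$ and $m>n/2$. The
Main Theorem, stated in Section 3, contains the following.
\begin{itemize}
\item Only the zero potential has zero data.
\item For $S=-\Id$, a potential which is analytic in the angular variables,
for example a radial one, shares its data with no other potential. No
smallness, symmetry or analyticity is required of the competitor.
\item For every $S$, the potentials in a given ball which share their data
with another one, or at which the differential is not injective, form a
set of infinite codimension.
\end{itemize}
In \cite{MU} it is asked whether the projected map is a global isomorphism,
or at least a local isomorphism everywhere. Proposition~\ref{P3} shows that,
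as a map of complex potentials, it is neither.

Local uniqueness near generic potentials goes back to Eskin and Ralston
\cite{ER1,ER2} and Stefanov \cite{S2}; for even dimensions see also
\cite{W}. The closest global result is due to Rakesh and Uhlmann \cite{RU}.
For $n=3$ and $S=-\Id$ they prove uniqueness when the angular derivatives
of the \emph{difference} of the two potentials are controlled, on every
sphere, by the difference itself. This separates two radial potentials, but
not a radial potential from an arbitrary one; neither their theorem nor ours
contains the other. They single out as the most basic open question whether
zero backscattering forces $V=0$, which is answered here. They also point
out a gap in the general uniqueness proof of \cite{Ra}. Ordered pairs of
potentials are treated in \cite{S1}, and a convex support is recovered under
a sign condition in \cite{HZ}. Smoothing estimates for the Born series, for
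$S=-\Id$ and potentials rougher than ours, are in \cite{BM,Me}.

There are two main steps. Because the transform is holomorphic and
semi-Fredholm, analyticity of the data under a symmetry group passes to the
potential. This is a form of the parameter trick used for parabolic
equations, as in \cite{An}. We then show that angular analyticity makes the
physical scattering solutions close to exponentials in certain complex
directions. They can therefore be used like the solutions of \cite{SU} to
prove a support theorem, in the spirit of \cite{BQ} but without analyticity
in the radius.

We do not prove that the unprojected transform is injective at
\emph{every} potential. That problem remains open.

\section{Scattering solutions}

Throughout, $n\ge2$, $m>n/2$ and $A=\Id-S$. Potentials are complex valued,
and the dot product is bilinear. Let $X_\rho=\dot H^m(B(\rho))$ consist of
the elements of $H^m(\bbR^n)$ supported in the closed ball of radius $\rho$,
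and let $\|\cdot\|_k$ be the norm of $H^k(\bbR^n)$. Recall that
$H^m\subset\mathcal C^0$ and
\begin{equation}\label{alg}
H^m\cdot H^k\subset H^k,\qquad |k|\le m.
\end{equation}

Write $z=\tau+i\sigma$, with $\tau\ge1$, and $R=(z^2-\Delta)^{-1}$, where
$\Delta=\sum\partial_j^2$. Factoring gives
\begin{equation}\label{res}
\big||\xi|^2+z^2\big|\ge\tau|z|,\qquad\xi\in\bbR^n.
\end{equation}
Let $\Sigma=\{\theta\in\bbC^n;\ \theta\cdot\theta=1\}$. For $V$ in a bounded
subset of $X_\rho$, $\theta\in\Sigma$ and $\tau$ large, the series
\[
u_V(x,z,\theta)=\sum_{j\ge0}(-RV)^je^{-z\theta\cdot x}
=e^{-z\theta\cdot x}\big(1+v_V(x,z,\theta)\big)
\]
converges in $H^{m+2}_{\rm loc}\subset\mathcal C^2$ and is holomorphic in
$(V,z,\theta)$. The correction $v=v_V$ satisfies
\begin{equation}\label{veq}
-\Delta v+2z\theta\cdot\nabla v+V(1+v)=0.
\end{equation}
Up to normalization, the generalized backscattering amplitude is
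\[
b_V(z,\theta)=\int e^{zS\theta\cdot x}V(x)u_V(x,z,\theta)\,dx.
\]
Put
\[
I_{V,W}q(z,\theta)=\int q\,e^{-zA\theta\cdot x}
\big(1+v_V(x,z,\theta)\big)\big(1+v_W(x,z,-S\theta)\big)\,dx.
\]
The operator $R$ is its own transpose, and
\[
V(1+RV)^{-1}-W(1+RW)^{-1}=(1+WR)^{-1}(V-W)(1+RV)^{-1}.
\]
This gives the familiar identities (compare \cite{S1,RU})
\begin{equation}\label{id}
b_V-b_W=I_{V,W}(V-W),\qquad db_V(q)=I_{V,V}q.
\end{equation}

For real $\theta$ set $G=e^{z\theta\cdot x}Re^{-z\theta\cdot x}$ and
$J_\theta f(x)=\int_0^\infty f(x-t\theta)\,dt$.

\begin{lem}\label{L1}
For $\chi\in\CIc(\bbR^n)$ and $k\ge0$, the operators $2z\chi G\chi$ are
bounded on $H^k$, uniformly in $z$ and $\theta\in\Sn$. If $\tau=1$ and
$|\sigma|\to\infty$, they converge strongly to $\chi J_\theta\chi$,
uniformly in $\theta$.
\end{lem}

\begin{proof}
Take $\theta=e_n$ and Fourier transform in $x'$. Then $2zG$ is convolution
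in $x_n$ with
\[
(z/\gamma)e^{zt-\gamma|t|},\qquad \gamma=(z^2+|\xi'|^2)^{1/2}.
\]
Here $a=\Re\gamma\ge\tau$ and $a\Im\gamma=\tau\sigma$, so
$a|\gamma|\ge\tau|z|$. If $a\le2\tau$ the kernel is bounded by $2$.
Otherwise its $L^1$ norm is at most $4$. This proves the bound for $k=0$.
Since $G$ commutes with derivatives, the general case follows by
interpolation.

For fixed $\xi'$ we have $\gamma-z\to0$. The kernel thus tends to $1$ on
$t>0$, while on a test function the part $t<0$ contributes $O(1/|z|)$, by
integration by parts. Dominated convergence in $\xi'$ gives the limit. It is
uniform in $\theta$ because the rotations of a function form a compact set.
\end{proof}

Since $v_V=\sum_{j\ge1}(-GV)^j1$, it follows that for large $\tau$
\begin{equation}\label{real}
\|\chi v_V\|_m\le C/|z|,\qquad\theta\in\Sn.
\end{equation}

To pass to complex directions we use the two constants theorem in the
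following form. Let $f$ be holomorphic in $\{w\in\bbC^d;\ |w|<\ell\}$, with
values in a Banach space. Suppose $\|f\|\le M_0M$ everywhere, with $M\ge1$,
and $\|f\|\le M_0$ at real points. Then
\begin{equation}\label{two}
\|f(iy)\|\le M_0M^{2|y|/\ell},\qquad y\in\bbR^d,\ |y|<\ell.
\end{equation}
Indeed, in the unit half disc the arc has harmonic measure
$\frac4\pi\arctan\epsilon\le2\epsilon$ at $i\epsilon$. We apply \eqref{two}
in complexified analytic charts of $\Sn$, with $\ell$ proportional to
$\tau/|z|$. Set
\[
\Sigma(\epsilon,z)=\{\theta\in\Sigma;\ |\Im\theta|\le\epsilon\tau/|z|\}.
\]

Call $V\in X_\rho$ \emph{angularly analytic}, and write $V\in\cA_\rho$, if
$g\mapsto V_g=V\circ g\in X_\rho$ is real analytic near the identity of
$\SO(n)$. Then $V_g$ extends holomorphically to a neighbourhood of the
identity in $\SO(n,\bbC)$. The linear space $\cA_\rho$ contains all elements
of $X_\rho$ with a finite expansion in spherical harmonics, so it is dense.

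\begin{lem}\label{L2}
Let $V\in\cA_\rho$ and $r_1>0$. For large $\tau$, the functions
$V(r\omega)$ and $v_V(r\omega,z,\theta)$ extend holomorphically in $\omega$
to a fixed neighbourhood of $\Sn$ in $\Sigma$. For $r>0$ they are
respectively bounded and $\mathcal C^2$ in $(r,\omega)$. There is $C$ such
that, for all small $\epsilon$, $r\le r_1$ and
$\omega,\theta\in\Sigma(\epsilon,z)$,
\begin{equation}\label{crude}
|v_V(r\omega,z,\theta)|\le C|z|^Ce^{C\epsilon\tau}.
\end{equation}
Where $\Re(r\omega\cdot\theta)\le-\rho-2$, the right side may be multiplied
by $e^{-\tau}$.
\end{lem}

\begin{proof}
Near $\omega_0\in\Sn$ write $\omega=g(\omega)\omega_0$, where $g$ is
holomorphic, real for real $\omega$, and $g(\omega_0)=\Id$. The extensions
are $V_g(r\omega_0)$ and $v_{V_g}(r\omega_0,z,g^{-1}\theta)$. They patch
together because they have the right values for real $\omega$.

Suppose $\omega$ and $\theta$ are within $\ell=\epsilon_0\tau/|z|$ of $\Sn$,
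with $\epsilon_0$ small and fixed. Then $|\Re(zg^{-1}\theta)|\le C\tau$, and
\eqref{alg}, \eqref{res} give $|v_V|\le C|z|^Ce^{C\tau}$. For real $\omega$
and $\theta$ they give $|v_V|\le C|z|^Ce^{\tau(\rho+r\omega\cdot\theta)}$,
and also $|v_V|\le C$ by \eqref{real}. Both claims now follow from
\eqref{two}.
\end{proof}

\section{Sobolev bounds}

The terms of the Born series for $b_V$ come from the multilinear forms
\begin{equation}\label{born}
b^j(V_1,\dots,V_j)=(-1)^{j-1}\int e^{zS\theta\cdot x}\,
V_1RV_2\cdots RV_j\,e^{-z\theta\cdot x}\,dx.
\end{equation}
By \eqref{res}, for any $\theta\in\bbC^n$,
\begin{equation}\label{bj}
|b^j|\le C^je^{2\rho|\Re(z\theta)|}(\tau|z|)^{1-j}\prod\|V_i\|_m.
\end{equation}
So for $\theta\in\Sn$ we have $b^j=\int e^{-zs}k^j(s,\theta)\,ds$, with
$k^j$ a distribution supported in $s\ge-2\rho$. We estimate it by the
convolution majorant of \cite{MU}, keeping $\tau$ as a free parameter.

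\begin{lem}\label{L3}
Suppose $|k|\le m$, $0\le l\le j-1$ and $k+l\ge0$, and set
$\nu=k+l+\frac{n-1}2$. Then for each $i$
\[
\|e^{-\tau s}k^j(V_1,\dots,V_j)\|_{H^\nu(\bbR\times\Sn)}
\le C^je^{C\tau}\tau^{2-2j}\|V_i\|_k\prod_{p\ne i}\|V_p\|_m,
\]
with $C$ independent of $j$ and $\tau\ge1$.
\end{lem}

\begin{proof}
Write $V_p=\chi V_p$ with $\chi\in\CIc$. For any fixed $N$, and
$w\in\bbC^n$ with $|w|\le4\tau$, this gives
\[
|\hat V_p(\xi+w)|\le Ce^{C\tau}
\big(\langle\cdot\rangle^{-N}*|\hat V_p|\big)(\xi).
\]
Express \eqref{born} through Fourier transforms. Use this bound for the
first and last factors, and \eqref{res} for the resolvents. The resulting
estimate also holds at complex points within $1/|z|$ of $\theta$, so by
Cauchy's inequalities
\begin{equation}\label{maj}
\begin{gathered}
|\nabla_\theta^ab^j(z,\theta)|\le
C_ae^{C\tau}|z|^a(\tau|z|)^{1-j}F(\sigma A\theta),\\
F=\langle\cdot\rangle^{-N}*|\hat V_1|*\dots*|\hat V_j|.
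\end{gathered}
\end{equation}
By \eqref{alg}, for $N$ large both $\|\langle\xi\rangle^kF\|_{L^2}$ and
$\sup_{|\xi|\le2}F$ are at most $C^j\|V_i\|_k\prod_{p\ne i}\|V_p\|_m$.

The square of the required norm is bounded by a multiple of
\[
\sum_{a\le\nu+1}\iint|z|^{2\nu-2a}|\nabla_\theta^ab^j|^2\,d\sigma\,d\theta.
\]
Insert \eqref{maj}, and note that $|z|^{1-j+l}\le\tau^{1-j+l}$ and
$\langle\sigma\rangle\le|z|\le\tau\langle\sigma\rangle$. On $|\sigma|\le1$
use the supremum of $F$. On $\pm\sigma\ge1$ substitute $\xi=\sigma A\theta$.
Fixed powers of $\tau$ are absorbed in $e^{C\tau}$.
\end{proof}

Put $\mu=m+\frac{n-1}2$. For $V$ in a bounded set and $\tau_0$ large, the
lemma shows that $k_V=\sum k^j(V,\dots,V)$ converges, holomorphically in
$V$, with
\begin{equation}\label{exp}
e^{-\tau_0s}k_V\in H^\mu(\bbR\times\Sn)\subset L^\infty.
\end{equation}
Its Laplace transform is $b_V$. For odd $n$, the Lax-Phillips kernel
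$\kappa_V(s,S\theta,\theta)$ of \cite{MU} is a constant multiple of
$\partial_s^{n-2}k_V$. Both vanish for $s<-2\rho$, so they carry the same
information on any half line $s<T$.

\section{Generalized backscattering transform}

Fix $T>0$, let $Y^\nu=H^\nu((-\infty,T)\times\Sn)$, and define
\[
\beta(V)=k_V\big|_{s<T},\qquad\beta^j=k^j\big|_{s<T}.
\]
We say that $E\subset X_\rho$ has \emph{infinite codimension} if, for every
$k\ge0$, the tuples $(V_0,\dots,V_k)$ for which
$V_0+\operatorname{span}(V_1,\dots,V_k)$ meets $E$ form a meagre subset of
$X_\rho^{k+1}$. Such a set is itself meagre, and the property is preserved
by countable unions. Call $S$ \emph{central} if it commutes with $\SO(n)$.
This is so for $S=-\Id$, and for every admissible $S$ when $n=2$.

\begin{theo}[Main Result]
Let $n\ge2$, $m>n/2$ and $T>0$, and let $S$ be orthogonal with $\Id-S$
invertible.
\begin{enumerate}
\item[(a)] The map $\beta:X_\rho\to Y^\mu$ is entire, with
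\begin{equation}\label{a}
\|V\|_m\le C\|\beta^1V\|_{Y^\mu},\qquad
\|\beta^j(V,\dots,V)\|_{Y^{\mu+1}}\le\frac{C^j\|V\|_m^j}{(j!)^2}\quad(j\ge2).
\end{equation}
Each $d\beta(V)$ has finite dimensional kernel and closed range.
\item[(b)] If $V\in X_\rho$ and $\beta(V)=0$, then $V=0$.
\item[(c)] The map $\beta$ is injective on $\cA_\rho$. If $S$ is central and
$V\in\cA_\rho$, then $d\beta(V)$ is injective, and $V$ is the only compactly
supported element of $H^m(\bbR^n)$ with data $\beta(V)$.
\item[(d)] If $T\ge2\rho$, then for all $V\in X_\rho$ outside a set of
infinite codimension, and all $N$,
\begin{equation}\label{lip}
\|W-V\|_m\le C_{V,N}\|\beta(W)-\beta(V)\|_{Y^\mu},\qquad
W\in X_\rho,\ \|W\|_m\le N.
\end{equation}
If $S$ is central, this holds for every $T>0$ and with $W\in X_N$ in place
of $W\in X_\rho$.
\end{enumerate}
\end{theo}

For $n$ odd and $m=\frac{n+1}2$, part (a) bounds the nonlinear terms of
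$\kappa_V$ in $H^3$ with the factor $(j!)^{-2}$. In \cite{MU} they are
bounded in $H^{5/2-\epsilon}$ with the factor $(j!)^{-2\epsilon}$,
$0\le\epsilon\le\frac12$. The substance of the theorem, however, is in
(b)--(d).

We prove (a) at once. Taking $\tau=j$ and $k=m$ in Lemma~\ref{L3} gives
\begin{equation}\label{gain}
\|\beta^j(V_1,\dots,V_j)\|_{Y^{\mu+l}}\le C_l^j(j!)^{-2}\prod\|V_i\|_m,
\qquad0\le l\le j-1.
\end{equation}
The Fourier transform of $k^1V$ in $s$ is $\hat V(\sigma A\theta)$, so
$\|V\|_m\le C\|k^1V\|_{H^\mu(\bbR\times\Sn)}$. Moreover $k^1V$ is even under
$(s,\theta)\mapsto(-s,-\theta)$. A partition of unity subordinate to $s<T$
and $s>-T$ then gives the first inequality in \eqref{a}.

All the data are supported in $s\ge-2\rho$, so Rellich's theorem applies.
Thus $d\beta(V)-\beta^1$ is compact, which completes (a). Likewise
$\beta-\beta^1$ maps bounded sets to precompact ones. Hence
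\begin{equation}\label{proper}
W_i\text{ bounded in }X_\rho,\ \beta(W_i)\text{ convergent}
\Longrightarrow W_i\text{ has a convergent subsequence}.
\end{equation}

\section{Proof of the uniqueness statements}

We begin by transferring analyticity from the data to the potential. By a
moment of $V$ we mean an integral $\int x^\alpha V\,dx$.

\begin{lem}\label{L4}
Let $W_y,q_y\in X_\rho$ be continuous in $y$ near $0\in\bbR^d$, with all
moments real analytic in $y$. If $\beta(W_y)$ is real analytic near $0$,
then so is $W_y$. If in addition $d\beta(W_y)q_y=0$, then so is $q_y$.
\end{lem}

\begin{proof}
Moments separate the points of $X_\rho$. So finitely many of them form a map
$M$ which is injective on the finite dimensional kernel of $d\beta(W_0)$.
Then $(d\beta(W_0),M)$ is injective with closed range, and has a bounded left
inverse $\Lambda$. The entire map $\Psi(W)=\Lambda(\beta(W),MW)$ has
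differential $\Id$ at $W_0$, so it has a holomorphic local inverse. For small
$y$,
\[
W_y=\Psi^{-1}\big(\Lambda(\beta(W_y),MW_y)\big),\qquad
q_y=d\Psi(W_y)^{-1}\Lambda(0,Mq_y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
For small $y\in\bbR^n$ let $W_y=V(\cdot-y)\in X_{\rho+1}$. Its moments are
polynomials in $y$. Also $k_{W_y}(s,\theta)=k_V(s-A\theta\cdot y,\theta)$
vanishes for $s<T/2$. By Lemma~\ref{L4}, with $T/2$ in place of $T$, the map
$y\mapsto W_y\in H^m\subset\mathcal C^0$ is real analytic near $0$. So $V$ is
real analytic on $\bbR^n$. Having compact support, it is zero.
\end{proof}

For (c) we must remove the exponential factor from \eqref{crude}. This can
be done near a point at which the incoming ray is moving towards the origin.

\begin{prop}\label{P1}
Let $V\in\cA_\rho$, $\theta_0\in\Sn$ and $x_0\cdot\theta_0<0$. There are
$\epsilon>0$ and a neighbourhood $U$ of $x_0$ such that, for
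$\chi\in\CIc(U)$ and large $\tau$,
\[
\|\chi v_V(\cdot,z,\theta)\|_m\le C|z|^{-1/2},\qquad
\theta\in\Sigma(\epsilon,z),\ |\theta-\theta_0|\le\epsilon.
\]
\end{prop}

\begin{proof}
It is enough to prove a bound $C|z|^C$. The stated one then follows from
\eqref{real} and \eqref{two} on decreasing $\epsilon$.

We first straighten the complex rays while keeping the radius real. Let
$r_0=|x_0|$, and let $\omega(y)$, $y\in\bbR^{n-1}$, be a chart of $\Sn$ with
$\omega(0)=x_0/r_0$. Take $\delta$ small and $r_1$ large, and put
\[
\mathcal D=\{(r,y);\ r_0-3\delta<r<r_1,\ |y|<\delta\}.
\]
For $|r_*-r_0|\le\delta/2$ and $\theta\in\Sigma$ near $\theta_0$, define
\[
p=r_*\omega(y),\qquad Q=\big((p\cdot\theta)^2+r^2-r_*^2\big)^{1/2},\qquad
\Phi(r,y)=p-(p\cdot\theta+Q)\theta,
\]
with $\Re Q\ge c>0$. Then
\[
\Phi\cdot\Phi=r^2,\qquad\theta\cdot\Phi=-Q,\qquad
\partial_r\Phi=-(r/Q)\theta,\qquad\Phi(r_*,y)=p.
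\]
The map $\Phi$ is holomorphic in $\theta$. For real $\theta$ it is a real
local diffeomorphism, because $p\cdot\theta\ne0$. It follows that
$\Phi/r\in\Sigma(C\epsilon,z)$ when $\theta\in\Sigma(\epsilon,z)$. So
$w=v_V\circ\Phi$ is defined by Lemma~\ref{L2}, and if $r_1$ is large enough
\begin{equation}\label{w}
|w|\le C|z|^Ce^{C\epsilon\tau}\text{ in }\mathcal D,\qquad
|w|\le C|z|^Ce^{(C\epsilon-1)\tau}\text{ for }r\ge r_1-1.
\end{equation}

For real $\theta$, pull back \eqref{veq} and multiply by $r/Q$. The result is
\begin{equation}\label{weq}
-\nabla\cdot(a\nabla w)+b\cdot\nabla w-2z\partial_rw
+(r/Q)(V\circ\Phi)(1+w)=0,
\end{equation}
where $\nabla=\nabla_{r,y}$. The coefficients $a$ and $b$ are smooth,
independent of $z$ and holomorphic in $\theta$, and $a$ is real, symmetric
and positive definite for real $\theta$. Every term of \eqref{weq} is
holomorphic in $\theta$, so the equation persists for complex $\theta$. For
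$\theta\in\Sigma(\epsilon,z)$ and $\xi\in\bbC^n$,
\[
\Re(\bar z\,a\xi\cdot\bar\xi)\ge(c\tau-C|z||\Im\theta|)|\xi|^2
\ge\tfrac12c\tau|\xi|^2.
\]
Let $E$ be Lipschitz and compactly supported in $\mathcal D$, with
$0\le E\le e^{r_1}$. Multiply \eqref{weq} by $\bar z|z|^{-2}E^2\bar w$,
integrate, and take the real part. After the Cauchy-Schwarz inequality we
obtain
\begin{equation}\label{en}
\frac{c'\tau}{|z|^2}\int E^2|\nabla w|^2+\int\partial_r(E^2)|w|^2
\le\frac C\tau\int(E^2+|\nabla E|^2)|w|^2+C.
\end{equation}

Let $\mathcal D_0=\{r_0-2\delta\le r\le r_1-1,\ |y|\le\delta/2\}$, and let
$\chi_0\in\CIc(\mathcal D;[0,1])$ equal $1$ on $\mathcal D_0$. Take
\[
E=\chi_0\exp\big(r+\gamma\tau\min(\phi,0)\big),\qquad
\phi=r-r_0+\delta-K|y|^2,
\]
with $K$ so large that $\phi\le-\delta$ for $|y|\ge\delta/2$. In
$\mathcal D_0$ we have
\[
\partial_r(E^2)=2(1+\gamma\tau1_{\phi<0})E^2,\qquad
\tau^{-1}(E^2+|\nabla E|^2)\le C(\tau^{-1}+\gamma^2\tau1_{\phi<0})E^2.
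\]
So if $\gamma$ is fixed and small, and $\tau$ is large, the contribution of
$\mathcal D_0$ to the right side of \eqref{en} is absorbed on the left.
Outside $\mathcal D_0$ either $\phi\le-\delta$ or $r\ge r_1-1$. Choose
$\epsilon$ so that $C\epsilon\le\min(\gamma\delta,1)$ in \eqref{w}. Then the
integrals involving $|w|^2$ over $\mathcal D\setminus\mathcal D_0$, on both
sides of \eqref{en}, are $O(|z|^C)$.

Now $E\ge1$ on $\{|r-r_0|\le\delta/2,\ |y|\le\delta'\}$ for some
$\delta'>0$. The $H^1$ norm of $w$ on this set is therefore $O(|z|^C)$, and
so is the $L^2$ norm of its trace on $r=r_*$. That trace is
$v_V(r_*\omega(y),z,\theta)$, at real points. Integrating in $r_*$ bounds
$v_V$ by $C|z|^C$ in $L^2$ near $x_0$. Finally apply interior elliptic
estimates to \eqref{veq}, using \eqref{alg}. Each gains a derivative at the
cost of a factor $C|z|$, and finitely many give the bound in $H^m$.
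\end{proof}

\begin{prop}\label{P2}
Let $V,W,q\in\cA_\rho$. If $I_{V,W}q(z,\theta)$ is uniformly bounded for
$\theta\in\Sn$ and large $\tau$, then $q=0$.
\end{prop}

\begin{proof}
Suppose not, and let $x_0=r_0e$, $|e|=1$, be a point of $\supp q$ of largest
modulus. For large $\nu$ and $\xi\in\bbR^n$ put
\[
\zeta=\nu e-i\xi=pe-i\xi',\qquad F(\xi)=\int q\,e^{\zeta\cdot x}\,dx,
\]
where $p=\nu-i\xi\cdot e$ and $\xi'\perp e$. Thus $F$ is the Fourier
transform of $e^{\nu e\cdot x}q$. We estimate it in three regions.

\emph{Nearly normal frequencies, $|\xi'|\le\epsilon|p|$.} The vector
$w=-i\xi'/p$ satisfies $|w|\le\epsilon$ and $|\Im w|\le\epsilon\nu/|p|$. Let
\[
N(w)=\big(A^{-1}(e+w)\cdot A^{-1}(e+w)\big)^{1/2},\qquad z=pN(w),\qquad
\theta=-A^{-1}(e+w)/N(w).
\]
Then $\theta\in\Sigma$ and $-zA\theta=\zeta$. The function $N$ is holomorphic
near $0$ and positive for real $w$. So $\tau=\nu(N(0)+O(\epsilon))$, $|z|$ is
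comparable to $|p|$, and
\[
\theta\in\Sigma(C\epsilon,z),\qquad|\theta-\theta_0|\le C\epsilon,\qquad
\theta_0=-A^{-1}e/N(0).
\]
Since $\theta_0\cdot A\theta_0=-S\theta_0\cdot A\theta_0=\frac12|A\theta_0|^2$,
both $\theta_0$ and $-S\theta_0$ have negative inner product with $x_0$.

Write $I_{V,W}q=\int qe^{\zeta\cdot x}(1+c_\xi)\,dx$. By
Proposition~\ref{P1}, there is $\chi\in\CIc$, equal to $1$ near $x_0$, such
that $\|\chi c_\xi\|_m\le C\nu^{-1/2}$ for all small $\epsilon$. On
$\supp((1-\chi)q)$ we have $e\cdot x\le r_0-2d$, for some $0<d<r_0/2$
independent of $\epsilon$. By \eqref{crude},
$|c_\xi|\le C|z|^Ce^{C\epsilon\nu}$ on $B(\rho)$. The hypothesis and
\eqref{two} give the same bound for $|I_{V,W}q|$. Fix $\epsilon$ with
$C\epsilon\le d$. Then
\[
|F(\xi)|\le\Big|\int qe^{\zeta\cdot x}\chi c_\xi\,dx\Big|
+C|\zeta|^Ce^{\nu(r_0-d)}.
\]
The integral equals $(2\pi)^{-n}(F*\widehat{\chi c_\xi})(\xi)$, so it is at
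most
\[
C\nu^{-1/2}\Big(\int|F(\xi-\eta)|^2\langle\eta\rangle^{-2m}\,d\eta\Big)^{1/2}.
\]
As $m>n/2$, the $L^2$ norm of this function is at most
$C\nu^{-1/2}\|F\|_{L^2}$.

\emph{Oblique frequencies, $|\xi'|\ge\epsilon|p|$.} By analytic continuation
from real rotations, $F(\xi)=\int q_g\,e^{g^{-1}\zeta\cdot x}\,dx$ for $g$
near the identity in $\SO(n,\bbC)$, and $q_g$ is supported in $B(r_0)$. Let
$J$ generate the rotations of the plane of $e$ and $\xi'$, with
$Je=\xi'/|\xi'|$. Take $g^{-1}=e^{i\alpha J}$, where
$\sinh\alpha=\epsilon'\nu/|\zeta|$ and $\epsilon'\le\epsilon/2$ is small and
fixed. Then $\Re(g^{-1}\zeta)=\nu\cosh\alpha\,e+\sinh\alpha\,J\xi$. Since
$|\xi'|\ge\epsilon|\zeta|/2$,
\[
|\Re(g^{-1}\zeta)|^2\le\nu^2-2\nu|\xi'|\sinh\alpha+|\zeta|^2\sinh^2\alpha
\le(1-\epsilon'^2)\nu^2.
\]
Hence $|F(\xi)|\le Ce^{\nu(r_0-d')}$ for some $d'>0$.

\emph{Very high frequencies, $|\xi|\ge e^{\gamma\nu}$.} Here the $L^2$ norm
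of $F$ is at most
$Ce^{-\gamma\nu}\|e^{\nu e\cdot x}q\|_1\le C\nu e^{\nu(r_0-\gamma)}$.

Use the first two estimates only for $|\xi|\le e^{\gamma\nu}$, with $\gamma$
small. Together the three give, for some $d''>0$,
\[
\|F\|_{L^2}\le C\nu^{-1/2}\|F\|_{L^2}+Ce^{\nu(r_0-d'')}.
\]
By Plancherel's theorem $\|e^{\nu e\cdot x}q\|_{L^2}=O(e^{\nu(r_0-d'')})$ as
$\nu\to\infty$. So $q=0$ in $e\cdot x>r_0-d''$, contrary to the choice of
$x_0$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
If $\beta(V)=\beta(W)$, then $k_V-k_W$ is supported in $s\ge T>0$. By
\eqref{exp} its Laplace transform, which is $I_{V,W}(V-W)$, is bounded for
$\tau\ge\tau_0+1$. Proposition~\ref{P2} therefore gives injectivity on
$\cA_\rho$.

Now let $S$ be central, $V\in\cA_\rho$ and $\beta(W)=\beta(V)$. Enlarge
$\rho$ so that $W\in X_\rho$. For $g\in\SO(n)$ we have
$\beta(W_g)(s,\theta)=\beta(W)(s,g\theta)$. So $\beta(W_g)=\beta(V_g)$, which
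is analytic in $g$. The moments of $W_g$ are polynomials in $g$.
Lemma~\ref{L4} shows that $W\in\cA_\rho$, and hence $W=V$.

Similarly, if $d\beta(V)q=0$ then $d\beta(V_g)q_g=0$, so $q\in\cA_\rho$ by
Lemma~\ref{L4}. By \eqref{id} and \eqref{exp}, $I_{V,V}q$ is bounded, and
Proposition~\ref{P2} gives $q=0$.
\end{proof}

\section{Fredholm property and the exceptional set}

We turn to (d). Suppose $d\beta(V)$ is injective and no other element of
$X_\rho$ has data $\beta(V)$. Then \eqref{lip} holds. Indeed, by
\eqref{proper} a sequence violating it has a subsequence converging to $V$,
and near $V$ the estimate holds because $d\beta(V)$ is bounded below. The
same applies in $X_N$. So only these two injectivity properties need to be
considered.

Let $S$ be central. For integers $N\ge\rho$, let $E_N$ consist of those
$V\in X_\rho$ such that either $d\beta(V)$ is not injective on $X_N$, or
$\beta(W)=\beta(V)$ for some $W\in X_N\setminus\{V\}$ with $\|W\|_m\le N$.
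The first condition is closed. If $V_i\to V$ satisfy the second, we may
assume by \eqref{proper} that the corresponding $W_i$ converge to some $W$.
Either $W\ne V$, or $\beta$ is not injective near $V$ and the first condition
holds. Thus $E_N$ is closed, and by (c) it is disjoint from $\cA_\rho$.
The tuples for which $\{V_0+\sum c_iV_i;\ |c|\le N'\}$ misses $E_N$ therefore
form an open set containing the dense set $\cA_\rho^{k+1}$. Hence
$\bigcup E_N$ has infinite codimension, which proves (d) in this case.

For general $S$ we use the part of the data which is odd under
$(s,\theta)\mapsto(-s,-\theta)$. Write
$d\beta(V)=\beta^1+\sum_{j\ge1}D_j(V)$, with $D_j$ homogeneous of degree $j$.
Given $\eta\in\bbR^n\setminus0$, write $\eta=\lambda A\theta_0$ with
$\lambda>0$ and $\theta_0\in\Sn$. Set
\begin{gather*}
\Theta_\pm=J_{\pm\theta_0}V+J_{\mp S\theta_0}V,\qquad
p_j^\pm=\frac1{j!}\Big(\frac{\pm i\Theta_\pm}{2\lambda}\Big)^j,\\
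p_j=\tfrac12(p_j^++p_j^-),\qquad p_j'=\tfrac12(p_j^+-p_j^-).
\end{gather*}
Let $\psi(\theta)$ be smooth and odd on $\Sn$, and equal to $1$ near
$\theta_0$.

\begin{lem}\label{L5}
Let $V,\phi\in\CIc(\bbR^n)$ and $h_t=t^{-m}e^{it\eta\cdot x}\phi$. For each
$\nu\ge0$, as $t\to\infty$,
\[
t^jD_j(V)h_t=\beta^1(p_jh_t)+\psi\beta^1(p_j'h_t)+o(t^{\nu-\mu})
\quad\text{in }Y^\nu.
\]
\end{lem}

\begin{proof}
By \eqref{id}, before restriction to $s<T$ the error has Laplace transform,
on $\tau=1$,
\[
t^{-m}\int e^{-i\xi\cdot x}e^{-A\theta\cdot x}\phi\,
\big[t^jc_j-p_j-\psi p_j'\big]\,dx,\qquad\xi=\sigma A\theta-t\eta.
\]
Here $c_j(x,z,\theta)$ is the term of degree $j$ in
$(1+v_V(\theta))(1+v_V(-S\theta))$. Use Lemma~\ref{L1} and the identity
$J_\theta(V(J_\theta V)^{l-1})=(J_\theta V)^l/l$. They show that $(2z)^jc_j$
is locally bounded, with all its $x$-derivatives, and tends to
$(-J_\theta V-J_{-S\theta}V)^j/j!$.

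Since $t/|z|\le C\langle\xi\rangle$, the Laplace transform is
$O(t^{-m}\langle\xi\rangle^{-N})$ for every $N$. The region
$|\sigma|\le t|\eta|/4$ is thus negligible. On each remaining half,
$\pm\sigma>t|\eta|/4$, we have $d\sigma\,d\theta\le Ct^{1-n}d\xi$. For fixed
$\xi$, $(\sigma/t,\theta)\to\pm(\lambda,\theta_0)$ and the bracket tends to
zero. Dominated convergence gives the case $\nu=0$.

For large $\nu$ each of the three terms is $O(t^{\nu-\mu})$ in $Y^\nu$, by
Lemma~\ref{L3} with a larger $m$. Interpolation completes the proof.
\end{proof}

Now let $T\ge2\rho$. Put $Z^\nu=H^\nu((-2\rho,2\rho)\times\Sn)$, and let
$O:Y^\nu\to Z^\nu$ take the odd part. Then $O\beta^1=0$.

\begin{lem}\label{L6}
If $q\in X_\rho$ and $OD_1(q):X_\rho\to Z^{\mu+1}$ is compact, then $q=0$.
\end{lem}

\begin{proof}
Take $\phi$ supported in the open ball. Since $h_t\to0$ weakly,
$OD_1(q)h_t\to0$ in $Z^{\mu+1}$. Let $V\in X_{\rho+1}$ be a smooth
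approximation to $q$. Lemma~\ref{L5} gives
\[
OD_1(V)h_t=t^{-1}\psi\beta^1(p_1'h_t)+o(1)\quad\text{in }Z^{\mu+1}.
\]
Multiply by $\psi$, and note that $(1-\psi^2)\beta^1(p_1'h_t)=O(t^{-\infty})$.
The first inequality in \eqref{a}, with $m+1$ in place of $m$, yields
\[
\|p_1'\phi\|_{L^2}\le C\limsup_{t\to\infty}\|OD_1(V)h_t\|_{Z^{\mu+1}}
\le C\|V-q\|_m.
\]
Let $V\to q$, and write $P_\theta=J_\theta+J_{-\theta}$ for the X-ray
transform. We find that, for every $\theta\in\Sn$,
\[
P_\theta q+P_{S\theta}q=0\quad\text{in }B(\rho).
\]
If $S\theta=-\theta$, this says $P_\theta q=0$ in the ball. Otherwise
$\theta$ and $S\theta$ are independent, and $P_\theta q$ is constant on each
disc cut from the ball by a plane parallel to both. The constant is zero,
since $P_\theta q$ is continuous and vanishes where $\theta$ is tangent to
the boundary of the disc. So all line integrals of $q$ vanish, and $q=0$.
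\end{proof}

To finish the proof of (d), let $\Gamma(V,q)$ denote either
$\beta(V+q)-\beta(V)$ or $d\beta(V)q$. We must show that the projection of
$\mathcal Z=\{(V,q);\ \Gamma=0,\ q\ne0\}$ to the first factor has infinite
codimension. In both cases $\partial_q\Gamma=d\beta(W)$ for some $W$. Also
$\partial_V\Gamma-D_1(q)$ is bounded into $Y^{\mu+2}$, by \eqref{gain}.

At a point of $\mathcal Z$, the range of $\partial_V\Gamma$ has infinite
dimension modulo the closed range $Y_0$ of $d\beta(W)$. Otherwise
$\partial_V\Gamma=d\beta(W)B$ on a closed subspace of finite codimension.
Here $B$ can be taken compact, because $\partial_V\Gamma$ is compact into
$Y^\mu$. As $O\,d\beta(W)$ is bounded into $Z^{\mu+1}$, the operator
$OD_1(q)$ would be compact into $Z^{\mu+1}$, contradicting Lemma~\ref{L6}.

Given $k$, choose a subspace $Y_1$ of the range of $\partial_V\Gamma$ with
\[
Y_1\cap Y_0=0,\qquad\dim Y_1=\dim\ker d\beta(W)+k+1.
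\]
Let $\pi$ be the orthogonal projection onto $Y_0+Y_1$. Near our point
$\pi\Gamma$ is a submersion, so its zero set is a manifold $\mathcal M$,
which contains $\mathcal Z$ locally. After shrinking $\mathcal M$, the
projection $(V,q)\mapsto V$ is Fredholm on it. Its index is that of
$d\beta(W):X_\rho\to Y_0+Y_1$, namely $-k-1$. Consequently
\[
\mathcal M\times\bbC^k\times X_\rho^k\ni(V,q,c,V_1,\dots,V_k)\longmapsto
\Big(V-\sum c_iV_i,V_1,\dots,V_k\Big)
\]
is a smooth Fredholm map of negative index between separable Hilbert
manifolds. By the Sard-Smale theorem \cite{Sm} such a map has meagre image.
Countably many of the manifolds $\mathcal M$ cover $\mathcal Z$, and the
proof of the Theorem is complete.

The arguments of this section apply with real scalars too. So (d) also holds
when all the potentials are required to be real.

\begin{cor}
Let $V,W\in H^m(\bbR^n)$ be real and compactly supported, with the same
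backscattering amplitude $(S=-\Id)$ for all directions and all positive
frequencies. If $V$ is zero, or radial, or angularly analytic about some
point, then $W=V$.
\end{cor}

\begin{proof}
Translate that point to the origin. The amplitudes continue meromorphically
to $\Re z>0$, so $b_V=b_W$, and (c) applies.
\end{proof}

\section{The projected transform}

Take $T=2\rho$. Let $L:Z^\mu\to X_\rho$ be a bounded left inverse of
$\beta^1$ which annihilates odd functions, and which commutes with the
rotations commuting with $S$. For $n$ odd and $m=\frac{n+1}2$, the map
$V\mapsto L_S(\kappa_V(s,S\theta,\theta))$ of \cite{MU} has the form
$L\beta$. There $L$ is a multiple of $\partial_s^{n-2}$, followed by
orthogonal projection in $H^2$ onto the range of the linearization, followed
by the inverse of the linearization. Any inner product on $H^2$ which is
invariant under rotations and $(s,\theta)\mapsto(-s,-\theta)$ may be used.

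\begin{prop}\label{P3}
Let $W\in X_\rho$ be smooth, radial and nonnegative, with $W(0)>0$. There is
$\zeta\in\bbC$ such that $L\beta$ is constant on an embedded holomorphic disc
through $\zeta W$. In particular $L\beta$ is not injective near $\zeta W$,
and its differential there is not invertible.
\end{prop}

\begin{proof}
By its real normal form, $S$ commutes with the rotations of some plane, say
that of $x_1,x_2$. Let $\Omega=-i(x_1\partial_2-x_2\partial_1)$, and call its
eigenspace with eigenvalue $l$ the $l$th mode. Define
\[
K_j=LD_j(W):X_{\rho+1}\to X_\rho\subset X_{\rho+1},\qquad
K(\zeta)=\sum_{j\ge1}\zeta^jK_j.
\]
These operators preserve modes, and on $X_\rho$ the differential of $L\beta$
at $\zeta W$ is $1+K(\zeta)$. Since $K_j$ factors through the inclusion
$Z^{\mu+j}\subset Z^\mu$, its singular values satisfy
$s_N(K_j)\le C_jN^{-j/n}$.

Fix $d=2n+2$, and let $M$ be the coefficient of $\zeta^{d-1}$ in
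$(1+K)^{-1}\partial_\zeta K$. It is a linear combination of products
$K_{j_1}\cdots K_{j_r}$ with $\sum j_i=d$. So $s_N(M)\le CN^{-d/n}$, and $M$
is of trace class. (For the standard facts on traces and determinants used
below, see \cite{Si}.) We suppose that $1+K(\zeta)$ is invertible on every
mode $l\ge1$ for every $\zeta$, and reach a contradiction in two steps.

\emph{The trace of $M$ on each mode $l\ge1$ is zero.} For large $\Lambda$,
define $K_j^\Lambda$, and with it $K^\Lambda$ and $M^\Lambda$, by keeping
only $|\sigma|\ge\Lambda$ in the inverse Laplace transform along $\tau=1$.
By \eqref{maj}, $\|K_j^\Lambda\|\le(C/\Lambda)^j$, and the bounds on singular
values hold uniformly. So $M^\Lambda\to0$ in trace norm, and
$\|K^\Lambda(\zeta)\|\le\frac12$ for $|\zeta|\le c\Lambda$.

In each term of $K-K^\Lambda$, deform the segment $[1-i\Lambda,1+i\Lambda]$
to the arc $|z|=|1+i\Lambda|$, $\tau\ge1$. For $|\zeta|\le c\Lambda$,
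\eqref{bj} shows that $(K-K^\Lambda)h$ is $L$ applied to an entire function
of $(s,\theta)\in\bbC^{n+1}$. On any fixed polydisc this function is bounded
by $e^{C\Lambda}\|h\|_m$. Truncating its Taylor series gives
\[
s_N(K-K^\Lambda)\le\exp(C\Lambda-cN^{1/(n+1)}).
\]
On the $l$th mode let $\Delta_\Lambda(\zeta)=\det[(1+K^\Lambda)^{-1}(1+K)]$.
The inequality $|\det(1+B)|\le\prod(1+s_N(B))$ gives
$\log|\Delta_\Lambda|\le C\Lambda^{n+2}$ in $|\zeta|\le c\Lambda$. By
assumption $\Delta_\Lambda$ has no zeros, and $\Delta_\Lambda(0)=1$. By the
Borel-Carath\'eodory inequality, the coefficient of $\zeta^{d-1}$ in
\[
\partial_\zeta\log\Delta_\Lambda=
\tr\big[(1+K)^{-1}\partial_\zeta K-(1+K^\Lambda)^{-1}\partial_\zeta K^\Lambda\big]
\]
is $O(\Lambda^{n+2-d})$. This coefficient is the trace of $M-M^\Lambda$ on
the mode, and the claim follows as $\Lambda\to\infty$.

\emph{These traces cannot all be zero.} Take $0\le f\in\CIc((1,2))$, not
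identically zero, and put $M_t=t^dMf(\Omega/t)^d$. By the first step
$\tr M_t=0$. The operator $M_t$ is a combination of products of the
operators $B_j=t^jK_jf(\Omega/t)^j$.

Lemma~\ref{L3}, with a larger $m$ for the smooth factors, gives
$\|K_jh\|_m\le C\|h\|_{m-j}$. On the modes $l\ge t$ we also have
$t\|h\|_{k-1}\le\|\Omega h\|_{k-1}\le C\|h\|_k$. Hence the $B_j$ are bounded
uniformly in $t$, and
\begin{equation}\label{Mt}
\|M_t\|\le C,\qquad\|M_th\|_m\le Ct\|h\|_{m-1},\qquad
s_N(M_t)\le Ct^dN^{-d/n}.
\end{equation}

Let $h_t$ be as in Lemma~\ref{L5}, with $\phi$ supported in the open ball of
radius $\rho$, and put $\ell=x_1\eta_2-x_2\eta_1$. Writing $f(\Omega/t)$ as a
Fourier integral of rotations shows that $f(\Omega/t)h_t=f(\ell)h_t+o(1)$ in
$H^m$. The term containing $\psi$ in Lemma~\ref{L5} is odd, so $L$ removes
it. Thus $B_jh_t=p_jf(\ell)^jh_t+o(1)$. Now
\[
1+\sum_{j\ge1}\zeta^jp_j=e^{i\zeta(\Theta_+-\Theta_-)/4\lambda}\cos(\zeta w),
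\qquad w=\frac{\Theta_++\Theta_-}{4\lambda}\ge0.
\]
The odd Taylor coefficients of the tangent are positive, so for some $c>0$
\begin{equation}\label{sym}
M_th_t=-c\,w^df(\ell)^dh_t+o(1).
\end{equation}

Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on
$B(\rho)$ and supported in $B(\rho+\delta)$. Then $\tr M_t$ is the trace of
$M_t\chi$ on $H^m(\bbR^n)$. Let $\Pi$ be the Fourier projection onto
$|\xi|>at$, where $a\ge1$. For large $t$, the norm of $\chi\Pi$ on $H^m$ is
at most $2$, and its norm from $H^m$ to $H^{m-1}$ is at most $2/(at)$. So by
\eqref{Mt}
\[
|\tr(M_t\chi\Pi)|\le C\sum_N\min(a^{-1},t^dN^{-d/n})\le Ca^{-1/2}t^n,
\]
with $C$ independent of $\delta$ and $a$. The remaining part is given by
\[
t^{-n}\tr(M_t\chi(1-\Pi))=(2\pi)^{-n}\int_{|\eta|\le a}
\int e^{-it\eta\cdot x}M_t(\chi e^{it\eta\cdot x})\,dx\,d\eta.
\]
The inner integral is bounded uniformly in $t$ and $\eta$, because
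$|\hat g(\xi)|\le C\langle\xi\rangle^{-m}\|g\|_m$ for $g\in X_\rho$. Split
$\chi=\phi+\chi_1$, where $0\le\phi\le1$ is supported in the open ball and
equals $1$ on $B(\rho-\delta)$. As $t\to\infty$, the contribution of
$\chi_1$ to the inner integral is at most
$C\|\chi_1\|_{L^2}+o(1)\le C\delta^{1/2}+o(1)$. That of $\phi$ is given by
\eqref{sym}. Let $t\to\infty$, then $\delta\to0$, then $a\to\infty$. We obtain
\[
\int_{\bbR^n}\int_{B(\rho)}w^df(\ell)^d\,dx\,d\eta=0.
\]
This is false, since $w>0$ for $x$ near the origin.

Hence for some $\zeta$ the operator $1+K(\zeta)$ has a null vector $h_0\ne0$
in a mode $l\ge1$, and $h_0=-K(\zeta)h_0\in X_\rho$. The kernel is finite
dimensional, so we may take $l$ maximal. Then $1+K(\zeta)$ is invertible on
the closed span $X'\subset X_\rho$ of the modes greater than $l$.

The Taylor coefficients of $L\beta$ at $\zeta W$ commute with the rotations,
so they add modes. As $2l>l$, the map
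\[
(\epsilon,h)\longmapsto L\beta(\zeta W+\epsilon h_0+h)-L\beta(\zeta W)
\]
takes $\bbC\times X'$ into $X'$. By the implicit function theorem it vanishes
along a holomorphic curve $h=h(\epsilon)\in X'$ with $h(0)=0$. The required
disc is $\epsilon\mapsto\zeta W+\epsilon h_0+h(\epsilon)$.
\end{proof}

For $S=-\Id$, part (c) of the Theorem shows that $\beta$ itself determines the
radial potential $\zeta W$. This failure of uniqueness is therefore caused by
the projection.

\end{document}
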